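# The stochastic harmonic map heat flow in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the harmonic map heat flow from the two-dimensional torus into $S^{N-1}$, forced by space-time white noise. This is the Langevin dynamics of the $O(N)$ sigma model. It is scaling critical, so the theory of Regularity Structures does not apply. For large $N$ we show that, after logarithmic renormalisations of the noise and of the field, the solutions have subsequential limits on a positive random time interval, and that no such limit is Gaussian. The proof constructs effective equations at all scales, with bounds uniform in the cut-off.

## 1. Introduction

The local theory of singular SPDEs [Hai14] rests on an analytic mechanism that Broux, Caravenna and Zambotti [BCZ23] separated from its formalism. A kernel is cut into scales, a Taylor polynomial is removed, and the remainder sums geometrically. To obtain a solution theory one then assumes *subcriticality*, so that finitely many explicit terms describe the solution. For manifold-valued equations with white noise, this confines the theory to one space dimension [BGHZ22].

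The purpose of this paper is to reach dimension two. We consider
$$\partial_tu=P_u(\Delta u+g\,\xi),\qquad u:[0,T]\times\mathbb T^2\to S^{N-1},\tag{1.1}$$
where $P_u$ projects onto $u^\perp$ and $\xi$ is an $\mathbb R^N$-valued space-time white noise. Our first main result is the following.

**Theorem 1.1 (Continuum limit).** *Let $N$ be large. Mollify $\xi$ at scale $\varepsilon=L^{-n}$, where $L$ is a fixed large integer. There are constants*
$$g_n^2\sim\frac{4\pi}{(N-2)|\log\varepsilon|},\qquad Z_n=|\log\varepsilon|^{\gamma+o(1)},\qquad \gamma=\frac{N-1}{2(N-2)},\tag{1.2}$$
*such that the solutions with constant initial datum, multiplied by $Z_n$, are tight up to random times that stay away from zero in probability. No limit point is Gaussian.*

See Theorem 3.1 for the precise statement. The constants in (1.2) are those predicted in [Pol75, BZ76]. The theorem follows from our second main result, stated precisely as Theorem 4.1.

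**Theorem 1.2 (Effective equations).** *At each scale $\ell=L^{-k}\ge\varepsilon$ that is small enough, a change of variables turns the regularised equation into a small, local, analytic perturbation of the harmonic map heat flow. This holds outside an event of probability $\ell^{100}$, uniformly in $\varepsilon$. The effective noise strength satisfies $g_k^2\sim4\pi/((N-2)|\log\ell|)$.*

Among critical equations, the two-dimensional stochastic heat flow [CSZ23] is a non-Gaussian limit of a linear problem. Gaussian fluctuations of the four-dimensional Anderson model are studied in [GR26, DS26]. The closest work is the recent preprint [Phi26] on the multicomponent $\Phi^4_4$ equation, which also uses a running coupling. That equation is polynomial and its noise is additive. For the equilibrium sigma model, see the hierarchical construction [GK86] and the $O(3)$ construction announced in [OAI26]. We know of no earlier construction of the dynamics (1.1).

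Our scheme of effective equations and our time-truncated kernels come from [Kup16]; see also [Duc25]. The proof has three further ingredients.

1. *Large fields do not occur.* At scale $\ell$, a fluctuation of fixed size has probability $e^{-c/g_k^2}=\ell^{c'N}$, while there are $\ell^{-4}$ boxes. Hence all deterministic constants must be independent of $N$.
2. *The noise is read in a moving frame*, rotated at every scale. This makes it additive to leading order, and gauge covariance leaves only two marginal coefficients. For moving frames see [Hél02], and for adapted rotations of the noise see [CCHS22].
3. *Fluctuations are controlled by a Cameron–Martin stability estimate* with no loss in the number of scales. Derivatives in the noise play a related role in [LOTT24], and our use of Gaussian isoperimetry follows [FO10].

We do not prove uniqueness of the limit or global existence, and we do not treat small $N$.

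### Organisation of the paper

- Section 2 fixes notation and recalls classical facts.
- Sections 3 and 4 state the two main results.
- Section 5 deduces the first from the second, which is proved in Section 6.
- The Appendix contains two technical proofs.

## 2. Classical results (revisited)

We choose, in this order, $L$ large, $r>0$ small, $N$ large and an integer $j_0$ large. Constants $C_0$ depend only on the mollifiers, and constants $C$ may also depend on $L$. Neither depends on $r$, $N$ or the cut-off. We set $\lambda_k=L^{-k}$.

### 2.1. Norms

Write $z=(t,x)$, $|z|=\max(|t|^{1/2},|x_1|,|x_2|)$ and $Q=[0,1]\times\mathbb T^2$. Fields are defined for $t\le1$ and vanish for $t\le0$. They may be complex. Vectors and matrices carry the Hilbert–Schmidt norm.

Each field has a *dimension* $d\in\{0,1,2\}$. For $k\in\frac12\mathbb N$ put $f_{z,k}(s,y)=f(t+\lambda_k^2s,x+\lambda_ky)$ and
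$$|f|_k(z)=\lambda_k^d\sup_{a\in\mathbb N^3}(a!)^{-3}\|\partial^af_{z,k}\|_{C^{1/2}([-1,0]\times[-1,1]^2)},\qquad\|f\|_k=\sup_Q|f|_k,$$
with the parabolic Hölder norm. These are algebra norms up to an absolute constant, and they admit cut-off functions. For $j\le k$ we have $|f|_k\le L^{-d(k-j)}|f|_j$. Any fixed derivative of $f$ is controlled at level $k$ by $|f|_{k-1/2}$. We call $\lambda_k^df$ the value of $f$ *in level-$k$ units*.

For $v\ge0$ define
$$\mathcal E_k^\theta v(z)=\sup_{y\in Q}e^{-\theta|y-z|/\lambda_k}v(y),\qquad\mathcal E_k=\mathcal E_k^1,\qquad\|v\|_{k,2}=\lambda_k^{-2}\|\mathcal E_kv\|_{L^2(Q)}.$$
Suppose a linear functional satisfies $|Tf|\le\epsilon\|f\|_k$ with $\epsilon\le1$, and $|Tf|\le C\mathcal E_k^{100}|f|_k(z)$. Cutting $f$ at distance $D\lambda_k$ from $z$ and optimising over $D$ gives
$$|Tf|\le C\epsilon^{9/10}\mathcal E_k|f|_k(z).\tag{2.1}$$

### 2.2. Moving frames

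Let $e$ be the last basis vector of $\mathbb R^N$ and $P=P_e$. Identify $v\in e^\perp$ with $ve^T-ev^T$, so that $\mathfrak{so}(N)=\mathfrak{so}(N-1)\oplus e^\perp$. For $\psi,v\in e^\perp$,
$$[\psi,[\psi,v]]=(\psi\cdot v)\psi-(\psi\cdot\psi)v.\tag{2.2}$$

A *connection* is an $\mathfrak{so}(N)$-valued form $J=J_0dt+J_1dx_1+J_2dx_2$, not necessarily flat, whose components have dimensions $2,1,1$. Write $J=A+B$ according to the splitting above, and set
$$\mathcal H_\nu(J)=B_0-\nu\sum_{i=1,2}(\partial_iB_i+[A_i,B_i]),\qquad J^R=R^{-1}JR+R^{-1}dR.$$
If $J=O^{-1}dO$ and $u=Oe$, then $\partial_tu-\nu P_u\Delta u=O\,\mathcal H_\nu(J)$. For $R=\exp X$,
$$J^R=J+dX+[J,X]-\tfrac12[X,dX]+\tfrac12[X,[X,J]]+\cdots.\tag{2.3}$$
For $\psi$ with values in $e^\perp$, write $J^\psi=J^{\exp\psi}$.

Conjugation by $\mathrm{diag}(-1,\dots,-1,1)$ fixes $A$ and reverses $B$, $\psi$ and $\mathcal H_\nu$. We call this symmetry *parity*. With $\mathcal L_\nu=\partial_t-\nu\Delta$, it gives
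$$\mathcal H_\nu(J^\psi)=\mathcal H_\nu(J)+\mathcal L_\nu\psi+\mathcal Q.\tag{2.4}$$
Each term of $\mathcal Q$ contains $\psi$. Each also contains a factor $A$, or else at least three factors among $B,\psi$. Derivatives are allowed on all factors.

### 2.3. Kernels and Schauder estimates

Fix $\varrho\ge0$ of Gevrey class 2, radial in $x$, with integral one and support in $(0,1)\times\{|x|<1\}$. Put $\varrho_j(t,x)=\lambda_j^{-4}\varrho(t/\lambda_j^2,x/\lambda_j)$.

Fix also $\vartheta$ of Gevrey class 2, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, with $\int_0^\infty(1-\vartheta)=0$. If $G_\nu$ is the heat kernel of $\mathcal L_\nu$, with $\nu\in[1/2,2]$, set
$$K_j=(1-\vartheta(t/\lambda_j^2))G_\nu,\qquad\rho_j=\delta-\mathcal L_\nu K_j.$$
Then $\int K_j=0$ and $\int\rho_j=1$. The kernel $\rho_j$ is smooth and vanishes for $t\le\lambda_j^2$.

Let $W_J(z,y)$ be parallel transport along the segment from $y$ to $z$. It satisfies
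$$W_{J^R}(z,y)=R(z)^{-1}W_J(z,y)R(y).\tag{2.5}$$
For a kernel $\mathsf k$, put $\mathsf k^Jf(z)=\int\mathsf k(z-y)W_J(z,y)f(y)\,dy$. Let $|\psi|_k^+$ be the sum of the norms of $\psi$, $\nabla\psi$, $\nabla^2\psi$ and $\partial_t\psi$, where $\psi$ has dimension $0$.

**Lemma 2.1 (Covariant Schauder estimates).**

*(a) If $\|J\|_j\le1$ and $\mathsf k\in\{\rho_j,\varrho_j\}$, then*
$$|\mathsf k^Jf|_j(z)\le C_0\lambda_j^{d-4}\int e^{-300|y-z|/\lambda_j}|f(y)|\,dy.$$

*(b) If $\|A\|_{k-1/2}\le1$ and $f$ has dimension 2, then $|K_{k-1}^Af|_k^+\le C\mathcal E_k^{200}|f|_k$.*

*Both operators are analytic in the connection. Their derivatives obey the same bounds with an extra factor $\mathcal E_j^{200}|\delta J|_j$, respectively $\mathcal E_k^{200}|\delta A|_{k-1/2}$.*

The proof is in Appendix A.1. We also use two classical facts.

- **Isoperimetry** [Bor75]. If a set of realisations of white noise has probability at least $1/3$, its enlargement by $\{\|h\|_{L^2}\le s\}$ has probability at least $1-C_0e^{-s^2/4}$.
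- **Entropy** [KT59]. The unit ball of $C^q([0,1]^3)$ has an $\epsilon$-net, for the supremum norm, with log-cardinality at most $C_q\epsilon^{-3/q}$.

## 3. Main result I: the continuum limit

Let $\xi$ be white noise on $t\ge0$. Let $u_n$ be the maximal classical solution of
$$\partial_tu_n=P_{u_n}(\Delta u_n+g_n\,\varrho_n*\varrho_n*\xi),\qquad u_n(0)=e,\tag{3.1}$$
extended by zero to $t<0$. Put $\varrho^{(k)}=\varrho_k*\varrho_{k+1}*\cdots$.

**Theorem 3.1.** *There are $L$ and $N_0$ such that the following holds for $N\ge N_0$. There are $j_0$, constants $g_n,Z_n$ satisfying (1.2), and random times $\tau_n$ smaller than the lifetime of $u_n$, with these properties.*

1. *$\mathbb P(\tau_n<\lambda_j^2)\le\lambda_j^{100}$ for $j_0\le j<n$.*
2. *Every subsequence has a further subsequence along which, on a suitable probability space, almost surely $\tau_n\to\tau>0$ and $Z_nu_n\to\Phi$ in $\mathcal D'(\{t<\tau\})$. The limit has every negative Hölder regularity.*
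3. *There are constants $\zeta_k=k^{\gamma+o(1)}$ such that, almost surely,*
$$0.9\le|\varrho^{(k)}*\Phi(t,x)|/\zeta_k\le1.1\qquad\text{whenever }2\lambda_k^2\le t<\tau.$$
4. *No Gaussian random distribution coincides almost surely with $\Phi$ on $\{t<\tau\}$.*

Item 3 is the form taken by the constraint $|u|=1$ in the limit. It shows that $\Phi$ is not a function on any open subset of $\{0<t<\tau\}$.

## 4. Main result II: effective equations

### 4.1. The recursion

Let $\eta$ be an $\mathbb R^N$-valued white noise on $Q$. It will be the noise seen in the moving frame. We construct functionals $E_k=\mathcal H_{\nu_k}-F_k$ and $M_k$, of dimensions $2$ and $0$. We start from
$$\nu_n=1,\qquad F_n(J)=g_nP\varrho_n^J\varrho_n^J\eta,\qquad M_n(J)=\varrho_n^J(1_{t>0}e).$$

Step $k$ uses three constants $\alpha_k,\alpha_k',c_k$, and the kernels $K_{k-1},\rho_{k-1}$ with $\nu=\nu_k$. Put
$$\ell_k(J)=\alpha_kB_0-\alpha_k'\sum_i(\partial_iB_i+[A_i,B_i]).$$
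Given $J$, we solve for $f$ in
$$\psi=K_{k-1}^Af,\qquad E_k(J^\psi)=\mathcal H_{\nu_k}(J)-\ell_k(J)-\rho_{k-1}^Af.\tag{4.1}$$
We call the solution $f_k(J),\psi_k(J)$, and define
$$\nu_{k-1}=\frac{\nu_k-\alpha_k'}{1-\alpha_k},\qquad g_{k-1}=\frac{g_k}{1-\alpha_k},\qquad F_{k-1}(J)=\frac{\rho_{k-1}^Af}{1-\alpha_k},$$
$$M_{k-1}(J)=c_k\,\varrho_{k-1}^J\big(\exp(\psi)M_k(J^\psi)\big).$$
Then
$$E_{k-1}(J)/g_{k-1}=E_k(J^\psi)/g_k.\tag{4.2}$$

Let $M_k^0(J)=\varrho_k^J\cdots\varrho_n^J(1_{t>0}e)$. Since $\varrho\ge0$, this functional has range $C_0\lambda_k$ and is bounded by $C_0$ on $\{\|J\|_k\le1\}$. We treat the pair $\mathbf F_k=(F_k,\,r(M_k-M_k^0))$ as one object. It satisfies
$$\mathbf F_{k-1}(J)=\mathbf S_{k-1}^J\big(\mathbf F_k(J)+\mathbf V_k(J)\big),\qquad\mathbf S_{k-1}^J=\big((1-\alpha_k)^{-1}\rho_{k-1}^A,\ \varrho_{k-1}^J\big),\tag{4.3}$$
where $\mathbf V_k=(V_k,V_k')$ is given by
$$V_k=f_k-F_k,\qquad V_k'(J)=r\big(c_k\exp(\psi)M_k(J^\psi)-M_k(J)\big).$$

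Set $\mathbb B_k=\{\|J\|_k\le r\}$ and $\|\mathbf F_k\|=\sup_{J\in\mathbb B_k}\|\mathbf F_k(J)\|_k$. Let $\mathcal S_k$ be the event that $\|\mathbf F_i\|\le r^2$ for $i=n,\dots,k$. Lemma 6.2 shows that step $k$ is defined on $\mathcal S_k$.

### 4.2. Choice of the constants

Fix a continuous $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Let $\mathbb E_k$ be the expectation weighted by $\prod_{i\ge k}\chi(\|\mathbf F_i\|/r^2)$ and normalised. Put
$$\bar{\mathbf F}_k=\mathbb E_{k+1}\mathbf F_k,\qquad\bar{\mathbf V}_k=\mathbb E_k\mathbf V_k.$$
The weight is invariant under spatial translations, the symmetries of the square, and $O(N-1)$. A superscript $(d)$ denotes the Taylor term of degree $d$ at $J=0$.

Let $z_*=(1,0)$. Let $\zeta$ be a symmetric cut-off supported in $[1/4,1]\times[-1/3,1/3]^2$ and equal to $1$ on $[1/2,1]\times[-1/4,1/4]^2$. The *test connections* are $\zeta v\,dt$ and $\zeta x_1v\,dx_1$, with $v\in e^\perp$. We require
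$$\bar V_k^{(1)}(B)(z_*)=0\ \text{ for the test connections }B,\qquad\bar V_k'(0)(z_*)=0.\tag{4.4}$$
By symmetry these are three scalar equations. Put $b=(N-2)\log L/(4\pi)$.

**Theorem 4.1.** *For every $n\ge j_0$ one can choose $g_n$ so that the following holds for $j_0\le k\le n$. All $o(\cdot)$ terms refer to $k\to\infty$ and are uniform in $n$.*

1. *$\mathbb P(\mathcal S_k^c)\le\lambda_k^{100}$.*
2. *$g_k^{-2}=bk+o(k)$, $\nu_k=1+o(1)$, and $\prod_{j_0<i\le k}c_i=k^{\gamma+o(1)}$.*
3. *Fix $j\ge j_0$. On $\mathcal S_j$ define $J_j=0$ and $J_k=J_{k-1}^{\psi_k(J_{k-1})}$ for $k>j$. Then $|M_k(J_k)-M_k^0(0)|\le Cr$, and*
$$\sup_z\mathbb E\big[1_{\mathcal S_j}|M_k(J_k)-M_k^0(0)|(z)\big]=o(1).$$

## 5. Proof of Main Result I

**Recovering the equation.** Fix $j_0\le j<n$. On $\mathcal S_j$ let $O_j=1$ and $O_k=O_{k-1}\exp\psi_k(J_{k-1})$. These fields are real and orthogonal, and $J_k=O_k^{-1}dO_k$.

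By (4.2), $E_n(J_n)$ is a multiple of $F_j(0)$. This vanishes for $t\le\lambda_j^2$ because of the support of $\rho_j$. By (2.5), $u=O_ne$ therefore solves (3.1) on $[0,\lambda_j^2]$ with the noise $O_n\eta$.

The construction is causal. Thus, for each dyadic $t$, the field $O_n(t)$ agrees almost surely on $\mathcal S_j$ with an orthogonal field measurable with respect to $\eta|_{[0,t]}$. Let $\tilde O$ be the limit of the corresponding left-point step functions where it exists, and the identity elsewhere.

Then $\tilde O$ is predictable and orthogonal, so the Itô product $\xi=\tilde O\eta$ is a white noise by Lévy's theorem. On $\mathcal S_j$ the step functions converge uniformly to the smooth field $O_n$, so there $\xi$ equals the pathwise product $O_n\eta$. By uniqueness of classical solutions, $u=u_n$ on $\mathcal S_j$ up to time $\lambda_j^2$.

**Tightness.** Set $Z_{n,k}=\prod_{j_0<i\le k}c_i$, $Z_n=Z_{n,n}$ and
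$$U_{n,k}=Z_{n,k}^{-1}\,\varrho_k*\cdots*\varrho_n*(Z_nu_n).$$
By (2.5), $U_{n,k}=O_kM_k(J_k)$ on $\mathcal S_j$ up to time $\lambda_j^2$. Moreover $|M_k^0(0)|\le1$, with $M_k^0(0)=e$ for $t\ge2\lambda_k^2$. Hence, for $t\le\lambda_j^2$ and all $k\ge j$ for which the terms are defined,
$$|U_{n,k}|\le2,\qquad\big||U_{n,k}|-1\big|+|U_{n,k}-U_{n,k+1}|\le\tfrac1{10}\ \text{ if }t\ge2\lambda_k^2.\tag{5.1}$$

Define $\tau_n$ as the largest $\lambda_j^2$, with $j_0\le j<n$, such that $u_n$ exists up to that time and satisfies (5.1). Put $\tau_n=0$ if there is none. This proves item 1.

Now telescope the convolutions:
$$Z_nu_n=Z_{n,j}U_{n,j}+\sum_{k=j}^n(\delta-\varrho_k)*(Z_{n,k+1}U_{n,k+1}),$$
where $Z_{n,n+1}U_{n,n+1}$ means $Z_nu_n$. Let $\varphi$ be an $L^1$-normalised $C^1$ test function at scale $\ell\le1$, supported in $\{t<\lambda_j^2\}$. On $\{\tau_n=\lambda_j^2\}$ we get
$$|Z_nu_n(\varphi)|\lesssim Z_{n,j}+\sum_kZ_{n,k+1}\min(1,\lambda_k/\ell)\lesssim_j\log^3(2/\ell).$$
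Prokhorov's and Skorokhod's theorems give item 2. Along a further subsequence, $Z_{n,k}\to\zeta_k$ for every $k$. Then $U_k=\zeta_k^{-1}\varrho^{(k)}*\Phi$ satisfies (5.1), which gives item 3.

**Non-Gaussianity.** Suppose a Gaussian field $\Phi'$ agrees with $\Phi$ on $\{t<\tau\}$. Define $U_k'$ from $\Phi'$ as above. The event $\mathcal G=\{\tau=\lambda_{j_0}^2\}$ has probability at least $0.99$.

Fix $z$ with $0<t<\lambda_{j_0}^2$. The Gaussian vectors $U_k'(z)$ are tight, by (5.1). By Theorem 4.1(3), each of their limit laws gives positive mass to the unit sphere. A Gaussian law with this property is a Dirac mass. Since the law of $1_{\mathcal G}U_k(z)$ is $O(N-1)$-invariant, this mass sits at $\pm e$. By (5.1), the sign $\sigma(z)$ is the same for all limit laws.

Dominated convergence now gives $\mathbb E[1_{\mathcal G}\int|U_k-\sigma e|]\to0$. But $U_k$ is bounded and tends to zero as a distribution, because $\zeta_k\to\infty$. This is a contradiction. ∎

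## 6. Proof of Main Result II

### 6.1. Conditional proof of Theorem 4.1

Define the local sizes
$$x_k=\mathcal E_k\sup_{J\in\mathbb B_k}|\mathbf F_k(J)-\bar{\mathbf F}_k(J)|_k,\qquad w_k=\mathcal E_k\sup_{\|B\|_k\le1}|DF_k(0)B|_k,$$
where $B$ is $e^\perp$-valued. Put $\epsilon_i=i^{-3/5}$ for $i\le n-\log n$, and $\epsilon_i=i^{-2/5}$ otherwise.

A *box of level $l$* is a cell of the grid of size $\lambda_l^2\times\lambda_l\times\lambda_l$. Let $\|\cdot\|_\square$ be the $L^4$ average on a box. The event $\Omega_k(s)$ requires that, for all $k\le i\le n$, all $0\le l\le i$ and all boxes of level $l$,
$$\|x_i\|_\square\le i^{-2/5}+sr^3L^{l-i},\qquad\|w_i\|_\square\le\epsilon_i+sr^3L^{l-i}.\tag{6.1}$$

For a random field $v$ at level $k$, write $v\prec k^{-\beta}$ if, for all $q<\infty$ and $\epsilon>0$,
$$\sup_z\|\mathcal E_k|v|_k(z)\|_{L^q(\mathbb P)}\le C_{N,r,L,q,\epsilon}\,k^{\epsilon-\beta}.$$
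Here $v$ is set to zero outside the event on which it is defined. For a multilinear map we take the supremum over its unit ball inside $\mathcal E_k$. A quantity is *negligible* if it is $O(\lambda_k^{10})$ in level-$k$ units.

Say that $g_n$ is *admissible down to $k$* if $bi/2\le g_i^{-2}\le2bi$ for $k\le i\le n$.

**Proposition 6.1.** *If $g_n$ is admissible down to $k\ge j_0$, then:*

*(i) $\|\bar{\mathbf F}_k\|\le r^2/4$ and $\|\bar F_k^{(1)}\|\le k^{-3/4}$.*

*(ii) $\mathbb P(\Omega_k(1)^c)\le\lambda_k^{100}$.*

*(iii) $\alpha_k,\alpha_k'\prec k^{-1}$ and $c_k-1\prec k^{-1/2}$. If $k\le n-2\log n$ then, for some $\kappa>0$,*
$$\alpha_k=(\tfrac b2+o(1))g_k^2,\qquad c_k=1+(\gamma b+o(1))g_k^2,\qquad\alpha_k'-\nu_k\alpha_k=O(k^{-1-\kappa}).$$

By (i) at the levels $i\ge k$, on $\Omega_k(2)$ we have $\|\mathbf F_i\|\le r^2/2$. So $\Omega_k(2)\subset\mathcal S_k$, and the weight in $\mathbb E_k$ equals one there. By (iii), the increments of $\nu_k$ are summable, so $\nu_k\in[1/2,2]$ and $\nu_k=1+o(1)$.

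*Proof of Theorem 4.1.* By (iii), $g_{k-1}^{-2}=g_k^{-2}-b+o(1)$ for $k\le n-2\log n$. The remaining steps change $g^{-2}$ by $o(n)$ in total. Hence, once the ratio $g_k^{-2}/(bk)$ exceeds $1.1$, it stays above $1.05$ for as long as it is admissible. Once it is below $0.9$, it stays below $0.95$.

All steps depend continuously on $g_n$. The two alternatives therefore define disjoint, non-empty, open subsets of the interval of admissible initial values. By connectedness, some $g_n$ belongs to neither, and it is admissible down to $j_0$.

Item 1 follows from (ii), and item 2 from summing (iii). Item 3 follows from (6.2), (6.5) and Lemmas 6.6 and 6.7 below. ∎

We prove Proposition 6.1 by descending induction. The $\prec$ estimates are derived afresh at each level from the explicit bounds (i) and (ii). Their constants therefore do not accumulate, and they are absorbed by taking $j_0$ large.

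### 6.2. One step

**Lemma 6.2.** *On $\mathcal S_k$, for $J\in\mathbb B_{k-1/2}$, equation (4.1) has a unique solution with $\|f\|_k\le r^{3/2}$. It is causal and analytic in $J$, and $\|f\|_k\le Cr^2$. Conditions (4.4) determine constants with $|\alpha_k|+|\alpha_k'|+|c_k-1|\le Cr^2$. Moreover*
$$|D\mathbf F_k(J)\delta J|_k\le Cr\,\mathcal E_k^{100}|\delta J|_k\qquad\text{if }\|J\|_k\le3r/4,\tag{6.2}$$
$$\|\mathbf V_k(J)\|_k\le Cr^3,\qquad|D\mathbf V_k(J)\delta J|_k\le Cr^2\mathcal E_k^{100}|\delta J|_{k-1/2}.\tag{6.3}$$

*Proof.* Equation (4.1) reads $f=F_k(J^\psi)-\ell_k(J)-\mathcal N(J,f)$, where
$$\mathcal N(J,f)=\mathcal H_{\nu_k}(J^\psi)-\mathcal H_{\nu_k}(J)-f+\rho_{k-1}^Af.$$
By Lemma 2.1 and (2.4), $\mathcal N$ is analytic on a ball of radius independent of $r$. It satisfies $\mathcal N(J,0)=0$ and $D_f\mathcal N(0,0)=0$. Also $\|J^\psi\|_k\le r/2$, and $DF_k=O(r)$ there by Cauchy's estimate. So for $|\alpha_k|,|\alpha_k'|\le r$ the equation is a contraction with constant $Cr$.

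Assume (6.2) at level $k$. Differentiate the equation and sum a Neumann series in the norm weighted at a given point. This gives (6.3) for $V_k+\ell_k$. The first two conditions in (4.4) thus form a fixed point problem for $(\alpha_k,\alpha_k')$, whose map is analytic and $O(r^2)$ on a ball of radius $r$. It is a contraction. The third condition is linear in $c_k$. Now (6.3) follows for both components.

It remains to prove (6.2) with a uniform constant. Let $\Lambda_k$ be the best constant at level $k$. Then $\Lambda_n\le Cr$, since $\mathbf F_n$ has finite range. The Neumann series and Lemma 2.1(a) give
$$|D\mathbf F_{k-1}\delta J|_{k-1}\le C(\Lambda_k+r^2)\,\mathcal E_{k-1}^{200}|\delta J|_{k-1}.$$
Split $\delta J$ at distance $D\lambda_{k-1}$. Use this bound for the far part, and Cauchy's estimate on $\mathcal S_{k-1}$ for the near part. We obtain
$$\Lambda_{k-1}\le Ce^{100D}r+Ce^{-100D}(\Lambda_k+r^2).$$
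A fixed large $D$ closes the induction. ∎

### 6.3. Power counting

The next lemma is proved in Appendix A.2. It uses (ii) at level $k$.

**Lemma 6.3.** *Up to negligible errors:*

*(a) If $\mathsf T$ is a translation forward in time, with $z,\mathsf Tz\in Q$, then in level-$k$ units*
$$|\bar{\mathbf V}_k(J)(z)-\bar{\mathbf V}_k(\mathsf TJ)(\mathsf Tz)|\le Cr^2e^{-\sqrt t/\lambda_k}.$$
*For $t\ge1/4$, averages of compositions of $O(\log k)$ consecutive steps are translation invariant in the same sense.*

*(b) $\bar V_k^{(2)}(\zeta J)(z_*)=0$ for constant $J$ with $J_0=0$.*

**Lemma 6.4.** *Assume Proposition 6.1 at the levels $k>j$. Then $\|\bar{\mathbf F}_j\|\le Cr^{5/2}$. Moreover, fix one of the two components and $d\le3$. Let $\epsilon_{k,d}$ bound the Taylor terms of degree at most $d$ of that component of $\bar{\mathbf V}_k$ on $\mathbb B_{k-1/2}$. Then that component of $\bar{\mathbf F}_j^{(d)}$ is bounded on $\mathbb B_j$ by*
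$$C\sum_{k>j}2^{j-k}(\epsilon_{k,d}^{9/10}+\lambda_k).$$

*Proof.* Let $J\in\mathbb B_j$ and $m=k-j$. Iterating (4.3) writes $\bar{\mathbf F}_j(J)$ as the sum over $k>j$ of $\mathbf S_j^J\cdots\mathbf S_{k-1}^J\bar{\mathbf V}_k(J)$, with errors negligible at level $k$. By Lemma 2.1(a), this product of operators maps weighted $L^1$ to the level-$j$ norm with constant $C_0^m$.

Since $L\ge2C_0$, it suffices to bound the average of $|\bar{\mathbf V}_k^{(d)}(J)|$ over a level-$j$ box, in level-$j$ units, by $CL^{-m}(\epsilon_{k,d}^{9/10}+\lambda_k)$. Terms of higher degree must contribute $Cr^3L^{-m}$.

For the first component, the change of units costs $L^{2m}$. The degree zero term vanishes by parity. Terms of degree at least three gain $L^{-3m}$ by Schwarz's lemma. For degrees one and two, translate $z$ to $z_*$. By Lemma 6.3(a), the error is at most $C\epsilon_{k,d}^{9/10}L^{-m}e^{-\sqrt t/(10\lambda_k)}$ plus a negligible term. Averaging in $t$ gains a further $L^{-2m}$.

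In degree one, replace $J$ by $\zeta$ times its Taylor polynomial. We keep the value of $J_0$ and the affine spatial expansions of $J_1,J_2$. By (2.1) and (6.3), the error is $C\epsilon_{k,1}^{9/10}L^{-3m}$. The functional vanishes on this polynomial, by parity, the symmetries of the square and (4.4).

In degree two, replace $J$ by its spatial components at the point. The error is again of order $L^{-3m}$, and Lemma 6.3(b) applies.

For the second component, the change of units costs nothing. Terms of positive degree gain $L^{-m}$. The degree zero term vanishes at $z_*$, so its average gains $L^{-2m}$ by Lemma 6.3(a). ∎

The same expansion shows that $\bar F_k^{(1)}$ is negligible on the test connections near $z_0=(3/4,0)$. Likewise $\bar M_k(0)-e$ is negligible there.

### 6.4. Stability under shifts of the noise

A dot denotes the derivative with respect to $\eta$ in a real direction $h\in L^2(Q)$, at fixed $J$. Put $\|h\|=\|h\|_{L^2}$.

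**Lemma 6.5.** *On $\Omega_{j+1}(2)$, the function $\mathsf s_j=\sup_{J\in\mathbb B_j}|\dot{\mathbf F}_j(J)|_j$ satisfies*
$$\|\mathsf s_j\|_{j,2}\le Cg_j\|h\|.$$
*Moreover, let $\varphi$ be an $L^2$-normalised Schwartz function at level $l\le j$, supported in $\{t<1\}$. For some $c>0$,*
$$\big|\langle\dot F_j(0)-g_jPh,\varphi\rangle\big|\lesssim_\varphi g_j\,(j^{-c}+2^{-c(j-l)})\|h\|.\tag{6.4}$$

*Proof. Step 1: local sizes.* Put $J_j=0$, $J_k=J_{k-1}^{\psi_k}$ and $y_k=\sum_{j<i\le k}2^{i-k}x_i$. The fixed point equation gives
$$\mathcal E_k|f_k|_k\le Cx_k+Cr\,\mathcal E_{k-1}|J_{k-1}|_{k-1}.$$
By parity, the increment $A_k-A_{k-1}$ is at least quadratic. Induction therefore yields
$$\mathcal E_k\big(|J_k|_k+|f_k|_k+|\psi_k|_k^+\big)\le Cy_k,\qquad|A_k|_k\le Cy_k^2.\tag{6.5}$$

Set $\mathsf W_k=(w_k+r^{-2}y_k^2)^{9/10}$ and $\omega_k=\epsilon_k^{9/10}$. We claim that
$$\big|DF_k(J_k)\,\partial_\psi J^\psi\phi\big|_k\le C\mathsf W_k\,\mathcal E_k|\phi|_k^+.\tag{6.6}$$
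The $A$-part of the direction $\partial_\psi J^\psi\phi$ carries a factor $y_k$. By parity, $\bar F_k^{(1)}$ vanishes in $A$-directions, and $\bar F_k^{(2)}$ only pairs $A$ with $B$.

Cut both $J_k$ and the direction at distance $D\lambda_k$, and expand at $J=0$. Cauchy's estimates and (6.5) bound the result by $Ce^{3D}(w_k+r^{-2}y_k^2)\mathcal E_k|\phi|_k^+$. By (6.2), the cutting error is $Ce^{-99D}\mathcal E_k|\phi|_k^+$. Optimising over $D$ proves (6.6).

By (6.1), the $L^2$ average of $\mathsf W_k$ on a box of level $l$ is at most $C(\omega_k+r2^{l-k})$. Write $|p|=|p_0|^{1/2}+|(p_1,p_2)|$ for frequencies. If $\hat q$ is supported in $\{|p|\le\lambda_l^{-1}\}$, the Plancherel–Pólya inequality gives
$$\big\|\mathsf W_k\mathcal E_k|q|_k\big\|_{k,2}\le C(\omega_k+r2^{l-k})\|q\|_{L^2}.\tag{6.7}$$

*Step 2: the linearised recursion.* Let $q_k=\dot F_k(J_k)/g_k$ and $\phi_k=\dot\psi_k/g_k$. Differentiating (4.2) gives
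$$q_{k-1}=q_k-\mathcal L_{\nu_k}\phi_k+a_k,\qquad|a_k|_k\le C\mathsf W_k\mathcal E_k|\phi_k|_k^+,$$
by (2.4), (6.5) and (6.6). Put $\phi_k'=\phi_k-K_{k-1}*q_k$ and
$$v_k=q_{k-1}-\rho_{k-1}*q_k=a_k-\mathcal L_{\nu_k}\phi_k'.$$
The differentiated fixed point equation gives $|\dot f_k/g_k-q_k|_k\le C\mathsf W_k\mathcal E_k|q_k|_k$. Replacing $W_A$ by $1$ costs a factor $Cy_k^2$. Hence
$$\big\||\phi_k'|_k^+\big\|_{k,2}+\big\||v_k|_{k-1}\big\|_{k-1,2}\le C\big\|\mathsf W_k\mathcal E_k|q_k|_k\big\|_{k,2}.\tag{6.8}$$

*Step 3: summation over the scales.* Extend $q_n$, $a_k$ and $\phi_k'$ by zero to $t>1$, and extend $v_k$ by its second expression. By causality this does not affect earlier times. Put $v_{n+1}=q_n$ and
$$\mathfrak q=|\hat q_n|+\sum_{j<k\le n}(1+\lambda_k|p|)^{-3}|\hat v_k|,\qquad\mu_k=\omega_k\log^2k+\min\big(\lambda_k|p|,(\lambda_k|p|)^{-1}\big)^\beta,$$
where $L^\beta=\sqrt2$. The essential point is that
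$$\sum_{k>j}\omega_k^2\log^4k\le Cj^{-0.07},\qquad\text{hence}\qquad\sup_p\sum_k\mu_k^2\le C.$$

Let $\Pi_{k,i}=\rho_k*\cdots*\rho_{i-1}$. Since $|\hat\rho_l-1|\le C\min(1,\lambda_l|p|)$, we have $|\hat\Pi_{k,i}|\le C|\hat\rho_k|(1+\lambda_k|p|)^C$ for $i>k$. Now
$$q_k=v_{k+1}+\sum_{i>k}\Pi_{k,i}*v_{i+1}.$$
The Fourier transform of the sum is bounded by $\mathfrak q$ times a function with Gevrey-2 decay at level $k$. Its level-$k$ norms are therefore controlled by Sobolev embedding and Plancherel's theorem.

Put $d_k=\|\mu_k\mathfrak q\|_{L^2}+\||v_{k+1}|_k\|_{k,2}$. Decompose into the shells $\lambda_k|p|\approx L^{-m}$ for $m\le2\log_2k$, together with one low-frequency and one high-frequency piece. Then (6.7) gives
$$\big\|\mathsf W_k\mathcal E_k|q_k|_k\big\|_{k,2}\le Crd_k.$$
Since $\int K_{k-1}=0$, we also get $\||\phi_k|_k^+\|_{k,2}\le Cd_k$. Apply the dual form of (6.7) to $a_k$, with the same shells, and apply (6.8) to $\phi_k'$. This gives
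$$\big\|\mu_k^{-1}(1+\lambda_k|p|)^{-3}\hat v_k\big\|_{L^2}\le Crd_k.\tag{6.9}$$

Put $S^2=\sum_kd_k^2$. By Cauchy–Schwarz and (6.9), $\|\mathfrak q\|_{L^2}\le C\|h\|+CrS$. By (6.8), $S\le C\|\mathfrak q\|_{L^2}+C\|h\|+CrS$. Thus $S+\|\mathfrak q\|_{L^2}\le C\|h\|$, and
$$\big\||\dot F_j(0)|_j\big\|_{j,2}\le Cg_j\|h\|.\tag{6.10}$$

To obtain (6.4), pair $q_j=\sum_{i\ge j}\Pi_{j,i}*v_{i+1}$ with $\varphi$. For $i<n$ use (6.9) and Cauchy–Schwarz. For $i=n$, replacing $W_{J_n}$ by $1$ costs the local $L^2$ average of $y_n$, which is controlled by (6.1). Removing the mollifiers costs $CL^{l-j}$.

*Step 4: general backgrounds.* The fixed point equation gives $|\dot{\mathbf V}_k(J)|_k\le Cr\,\mathcal E_k\mathsf s_k$. For $J\in\mathbb B_{k-1}$, Schwarz's lemma gives $|\dot F_k(J)-\dot F_k(0)|_k\le2L^{-1}\mathsf s_k$.

By Lemma 2.1(a), passing from $\|\cdot\|_{k,2}$ to $\|\cdot\|_{k-1,2}$ through $\mathbf S_{k-1}^J$ costs $C_0$ on the first component and $C_0L^{-2}$ on the second. So (4.3), together with (6.10) at base level $k$, yields
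$$\|\mathsf s_{k-1}\|_{k-1,2}\le Cg_k\|h\|+(C_0/L+Cr)\|\mathsf s_k\|_{k,2}.$$
Iterate, starting from $\|\mathsf s_n\|_{n,2}\le Cg_n\|h\|$. ∎

Choose $s_k=C\sqrt k$ such that $C_0e^{-s_k^2/4}\le\lambda_k^{110}$. By Lemma 6.5 and Cauchy's estimate, the left-hand sides of (6.1) have Lipschitz constant at most $Cg_ir^{-1}L^{l-i}$ in $h$. We now **choose $N$ so large** that
$$Cg_is_i/r\le r^3.$$
This is possible because $g_is_i\le C/\sqrt b$ and $C$ does not depend on $N$.

Descending induction on $i$ shows that shifts with $\|h\|\le s_k$ map $\Omega_k(1)$ into $\Omega_k(2)$. Suppose a real random variable $Y$ satisfies $|\dot Y|\le\Lambda\|h\|$ on $\Omega_{k+1}(2)$. Isoperimetry, applied to the intersections of $\Omega_{k+1}(1)$ with $\{Y\le\operatorname{med}Y\}$ and $\{Y\ge\operatorname{med}Y\}$, gives
$$\mathbb P(|Y-\operatorname{med}Y|>s\Lambda)\le2C_0e^{-s^2/4},\qquad s\le s_k.\tag{6.11}$$

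### 6.5. Typical sizes

**Lemma 6.6.** *We have $x_k\prec k^{-1/2}$. Let $i=k+m\le n$ with $1\le m\le\log k$, and let $|\varphi(y)|\le\lambda_k^{-4}e^{-|y-z|/\lambda_k}$. In level-$i$ units,*
$$\sup_{\|J\|_k\le L^mr/2}\Big|\int\varphi\cdot(\mathbf F_i-\bar{\mathbf F}_i)(J)\Big|\prec L^{-2m}k^{-1/2}.\tag{6.12}$$

*Proof.* For fixed $J$, Lemma 6.5 gives the Lipschitz constant $CL^{-2m}g_k$. So (6.11) applies, and it allows us to replace the median by the weighted mean.

It remains to take the supremum. By (6.2), up to an error $k^{-10}$, only the restriction of $J$ to distance $C\lambda_k\log k$ from $z$ matters. The functional is Lipschitz in a norm of strictly finer level, so only $O(\log k)$ derivatives matter. For every $q$, these derivatives, divided by $(a!)^3$, lie in $C^q$ balls whose radii are polynomial in $k$.

The entropy bound with $q$ large gives a net of log-cardinality $O(k^\epsilon)$, for any $\epsilon>0$. A union bound proves (6.12).

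The same argument applies to point values of $\mathbf F_{k+1}+\mathbf V_{k+1}$, using (6.3). Lemma 2.1(a) then gives $x_k\prec k^{-1/2}$. For $k=n$, this is a standard Gaussian bound on $\eta$ in a negative Sobolev norm. ∎

Two consequences of locality will be used freely. First, $\prec$ bounds multiply under multilinear composition. Indeed, by (6.2) the arguments can be cut at distance $\lambda_k\log^2k$, after which Hölder's inequality applies. Second, (6.12) extends to random test functions that are smooth at level $k$, by Fourier expansion on boxes.

**Lemma 6.7.**

*(a) $f_k^{(0)},f_k^{(1)},c_k-1\prec k^{-1/2}$, and $V_k(0),D_BV_k(0),\alpha_k,\alpha_k'\prec k^{-1}$.*

*(b) $w_k\prec k^{-1/2}$, and $w_k\prec k^{-7/10}$ if $k\le n-\log n$.*

*(c) The Taylor terms of $F_k,f_k,\psi_k$ up to degree three, and those of $M_k-M_k^0$ up to degree two, are $\prec k^{-2/5}$.*

*Proof.* (a) First take $\ell_k=0$. By (i), parity and Lemma 6.6, we have $F_k^{(0)},F_k^{(1)}\prec k^{-1/2}$. The fixed point equation transfers this bound to $f_k$ and $\psi_k$. The bound on $c_k$ follows.

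For $A=0$ we have $\mathcal N=\mathcal Q$, which is at least cubic. Its parts of degree zero and one in $B$ are thus $\prec k^{-1}$. In $F_k(B^\psi)-F_k(B)$, every term of degree at most one in $B$ has two small factors, except the one containing $\bar F_k^{(2)}(d\psi,B)$. That term vanishes by parity.

The contraction defining $\ell_k$ now gives $\alpha_k,\alpha_k'\prec k^{-1}$. Restoring $\ell_k$ preserves all these bounds.

(b) The first bound follows from (i) and Lemma 6.6. For the second, iterate (4.3) at $A=0$ over $m=\lfloor\log k/(4\log L)\rfloor$ steps. By (6.12) and Cauchy's estimate, the fluctuation of $D_BF_{k+m}(0)$ contributes $C_0^mL^{-m}k^{-1/2}$. By (a), the intermediate terms contribute $C_0^mL^mk^{-1}$. The mean is at most $k^{-3/4}$. For $L$ large the total is $\prec k^{-7/10}$.

(c) Every term of $V_k^{(2)}$ contains one of $f_k^{(0)},f_k^{(1)},F_k^{(1)},\ell_k$. Hence $V_k^{(2)}\prec k^{-1/2}$, and Lemma 6.4 gives $\bar F_k^{(2)}\prec k^{-0.45}$. It follows that $f_k^{(2)}$, $V_k^{(3)}$ and the terms of $V_k'$ up to degree two are $\prec k^{-0.45}$. A second application of Lemma 6.4, together with Lemma 6.6, concludes. ∎

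We can now close the induction for (i) and (ii). Lemma 6.4 and Lemma 6.7(a) at the levels $i>k$ give $\|\bar{\mathbf F}_k\|\le Cr^{5/2}$ and $\bar F_k^{(1)}\prec k^{-9/10}$. This is (i).

Lemmas 6.5, 6.6 and 6.7(b) then apply at level $k$. They bound the medians of $\|x_k\|_\square$ and $\|w_k\|_\square$ by $k^{-2/5}$ and $\epsilon_k$. Apply (6.11) with $s=s_k$, and take a union bound over at most $2\lambda_k^{-4}$ boxes. This gives (ii).

### 6.6. The running coupling

It remains to prove the asymptotics in (iii). Let $k\le n-2\log n$ and $i=k+m$, with $m=\lfloor\kappa_0\log k\rfloor$. Take $\kappa_0$ so small that all losses $C^m$ from changes of level are at most $k^{1/100}$. We omit these losses from the exponents below. Write $\simeq$ for equality up to $\prec k^{-1-\kappa}$ in level-$k$ units, for some $\kappa>0$.

Let $R(J)=\exp(\psi_{k+1})\cdots\exp(\psi_i)$, where each $\psi_l$ is evaluated at the connection produced by the preceding steps. Put $R'(J)=\exp(\psi_k)R(J^{\psi_k})$. Primes will refer to $R'$. Put
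$$\Psi=\sum_l\psi_l,\qquad X=\Psi+\tfrac12\sum_{l<l'}[\psi_l,\psi_{l'}].$$
Then $R=\exp X$ up to cubic terms.

Take $J=B$ to be a test connection, normalised at level $k$, and write $X=X_0+X_1(B)+\cdots$. By (6.5) and Lemma 6.7,
$$X_0\prec k^{-1/2},\qquad X_1\prec k^{-7/10},\qquad X_0'-X_0-\psi_k(0)\prec k^{-1}.$$
By $O(N-1)$ invariance, every $\mathfrak{so}(N)$-valued quantity at $J=0$ has mean zero. Also $\mathbb E_k\Psi_0\otimes\Psi_0=s(t)\,\mathrm{Id}$, and $\mathbb E_k\Psi_0\otimes\nabla\Psi_0=0$ by spatial translation invariance.

Let $\varphi$ be the kernel $\varrho_{k-1}*\cdots*\varrho_{i-1}$ based at $z_0$, and set $\sigma=\int\varphi\,(s'-s)$.

**The force.** By (4.2) and the remark after Lemma 6.4,
$$-\frac{g_i}{g_k}\int\varphi\,\ell_k(B)\simeq\int\varphi\,\mathbb E_k\big[E_i(B^{R'})-E_i(B^R)\big]^{(1)}.$$
We split $E_i=\mathcal H_{\nu_i}-\bar F_i-(F_i-\bar F_i)$ and treat the three terms in turn.

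For the first, insert (2.3). The terms linear in $B$, other than $\mathcal H_{\nu_i}(B)$, are as follows.

- $\mathcal L_{\nu_i}\Psi_1$. Its mean is negligible, since $\mathbb E_k\Psi_1$ is affine in $x$ and constant in $t$ near $z_0$, by Lemma 6.3(a).
- Terms containing $[[B_a,\Psi_0],\partial_a\Psi_0]$, or a single factor from $\mathfrak{so}(N-1)$ at $J=0$. They have mean zero.
- Products of $X_0$ and $X_1$, and cubic terms. They are $\simeq0$.
- The term $\frac12[\Psi_0,[\Psi_0,B]]$ in $B^R$. By (2.2) it contributes $-\frac{N-2}2\,s\,\mathcal H_{\nu_i}(B)$.

In $\bar F_i$, the term $\bar F_i^{(1)}B$ cancels in the difference. The term $\bar F_i^{(2)}(R^{-1}dR|_{J=0},B)$ has mean zero. The others are $\simeq0$ by (i) and Lemma 6.7(c).

For $\tilde F=F_i-\bar F_i$, the difference is
$$\simeq D\tilde F(0)[B,\psi_k(0)]+D^2\tilde F(0)(d\psi_k(0),B).$$
All arguments here are smooth at level $k$. By (6.12) and Cauchy's estimate, the integral against $\varphi$ is $\prec L^{-m}k^{-1}$, which is $\simeq0$.

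Using both test connections, we conclude that
$$\alpha_k\simeq\tfrac{N-2}2\sigma,\qquad\alpha_k'\simeq\nu_k\tfrac{N-2}2\sigma.\tag{6.13}$$

**The field.** Write $0^R=R^{-1}dR$ at $J=0$. By (2.5),
$$M_k(0)=c_{k+1}\cdots c_i\;\varrho_k*\cdots*\varrho_{i-1}*\big(R\,M_i(0^R)\big).$$
Compare this with the same identity for $k-1$, using $\bar M_k(0)\simeq\bar M_{k-1}(0)\simeq e$ near $z_0$.

The part $RM_i^0(0^R)$ is a mollification of $Re$, whose mean is $\simeq(1-\frac{N-1}2s)e$. The contribution of $M_i-M_i^0$ to the difference is $\simeq0$. For its mean, this follows from symmetry and Lemma 6.7(c). For its fluctuation, it follows from (6.12), as above. Hence
$$c_k-1\simeq\tfrac{N-1}2\sigma,\tag{6.14}$$
where the final mollification may change $\sigma$ by $o(g_k^2)$.

**The value of $\sigma$.** Up to errors that contribute $\simeq0$, we may freeze $\nu=\nu_k$ and write
$$\Psi_0=\Gamma_k*F_i(0),\qquad\Gamma_k=\sum_{k<l\le i}K_{l-1}*\Pi_{l,i},\qquad\mathcal L_\nu\Gamma_k=\delta-\Pi_{k,i}.$$
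We have $|\Psi_0'|^2-|\Psi_0|^2=(\Psi_0'-\Psi_0)\cdot(\Psi_0'+\Psi_0)$ and $\|\Gamma_k\|_{L^1}\le C\lambda_k^2$. So $\sigma$ is the mean of a quadratic form in $F_i(0)$ whose kernel is Schwartz at level $k$, uniformly in $m$.

By (6.4), (6.11) and parity, we may replace $F_i(0)$ by $g_iP\eta$ in this form, with error $o(g_k^2)$. As $k\to\infty$ we have $\nu\to1$, and the rescaled $\hat\Pi_{k,i}$ converges to a function $\hat\Pi$ equal to $1$ at the origin and to $0$ at infinity. Therefore
$$\frac{\sigma}{g_k^2}\longrightarrow\int_{\mathbb R^3}\frac{|1-\hat\Pi(L^2p_0,L\mathbf p)|^2-|1-\hat\Pi(p_0,\mathbf p)|^2}{p_0^2+|\mathbf p|^4}\,\frac{dp_0\,d\mathbf p}{(2\pi)^3}.$$
The measure in this integral is invariant under parabolic dilations. By telescoping, the integral equals the measure of the shell $\{1\le|\mathbf p|\le L\}$, which is $\log L/(4\pi)$. With (6.13) and (6.14), this proves (iii) and completes the proof of Proposition 6.1. ∎

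## Appendix A. Technical proofs

### A.1. Proof of Lemma 2.1

Rescale so that the kernel has unit range. The transport $W_J(z,y)$ is the Dyson series of $(z-y)\cdot J(y+s(z-y))$. By the algebra property, its local norm on the support of the kernel is at most $\exp(C_0(1+|z-y|))$. This holds as a function of $z$ with $y$ fixed, and also with $z-y$ fixed. In the second case $W_J-1$ has an extra factor $|z-y|$. The series can be differentiated in $J$ term by term.

The kernels in (a) are of Gevrey class 2 with Gaussian decay, so (a) follows.

For (b), write $K^Af=K*f+\int K(W_A-1)f$. In the first term, apply the classical parabolic Schauder estimate to each $\partial^af$. In the second, place the additional derivatives on $K(W_A-1)$. The result is integrable, because $|\nabla^2K|+|\partial_tK|\le C|z|^{-4}$ away from the origin. Derivatives falling on $A$ are absorbed by the passage from level $k-1/2$ to level $k$. ∎

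### A.2. Proof of Lemma 6.3

(a) Spatial translations are exact symmetries. For a time shift $s$, extend $\eta$ to $[0,1+s]$. Construct a second family $\mathbf F_i^s$ on $[s,1+s]$ from $\eta1_{t>s}$, with the same constants. It is a translate in law of the first.

Work on the event that both families satisfy $\mathcal S_k$. Let $\Delta_i$ be the best constant in
$$|\mathbf F_i(J)-\mathbf F_i^s(J)|_i(t,x)\le\Delta_i\,e^{-\sqrt{(t-s)_+}/\lambda_i},\qquad t\le1,$$
where $J$ ranges over the translated ball. By finite range, $\Delta_n\le Cr^2$.

Subtract the two fixed point equations and use (6.2). The differences of $f_i,\psi_i,\mathbf V_i$ obey the same bound, with constant $C(\Delta_i+r^2)$. By Lemma 2.1(a), the difference at level $i-1$ is at most $C(\Delta_i+r^2)e^{-2\sqrt{(t-s)_+}/\lambda_{i-1}}$. It is also at most $2r^2$. The geometric mean of these two bounds gives
$$\Delta_{i-1}\le Cr(\Delta_i+r^2)^{1/2},$$
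so $\Delta_i\le Cr^2$ for all $i\ge k$.

Both weights equal one outside an event of probability $2\lambda_k^{100}$, which proves the first claim. Composing $O(\log k)$ steps costs only a power of $k$, which proves the second.

(b) Let $H$ take values in $O(N-1)$, equal $1$ for $t\le0$, and be close to $1$ at level $k-1$. By (2.5), induction and uniqueness in Lemma 6.2,
$$V_k(J^H;H^{-1}\eta)=H^{-1}V_k(J;\eta)$$
whenever both noises lie in $\mathcal S_k$ and $J\in\mathbb B_{k-1}$. Since $H^{-1}\eta$ is a white noise, the same identity holds for $\bar V_k$ up to $O(\lambda_k^{100})$.

Take $H=\exp(sY)$ with $Y=\zeta\,(x_1a_1+x_2a_2)$ and $a_1,a_2\in\mathfrak{so}(N-1)$. Take $J=s'B$, with $B$ equal to $\zeta$ times a constant spatial $e^\perp$-valued form. Both sides are analytic and bounded for $|s|,|s'|\le\lambda_k^2$. Finite differences identify the coefficient of $ss'$ up to a negligible error. Since $Y(z_*)=0$, this gives
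$$2\bar V_k^{(2)}(dY,B)(z_*)+\bar V_k^{(1)}([B,Y])(z_*)=0$$
up to a negligible error.

The second term is negligible, by (4.4) and the symmetries of the square. Near $z_*$, the form $dY$ is an arbitrary constant spatial $\mathfrak{so}(N-1)$-valued form. The $AA$ and $BB$ parts of $\bar V_k^{(2)}$ vanish by parity, so (b) follows. ∎
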